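\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title[Fourier's law with self-consistent heat baths]{Fourier's law for anharmonic and collisional lattices with self-consistent heat baths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study lattices of particles with nonlinear Hamiltonian interactions, each particle being coupled to a Langevin heat bath. The temperatures of two opposite faces are prescribed. The others are determined by requiring that the interior baths supply no energy on average. We prove that Fourier's law holds in the stationary state. Bounded self-consistent profiles exist, and they converge to the solution of the nonlinear stationary heat equation. The state is in local equilibrium, and the conductivity is positive and given by the Green--Kubo formula. No smallness is required of the anharmonicity or of the temperature difference, and the coupling to the baths is arbitrary. The result covers the $\varphi^4$ crystal in every dimension, convex pinned Fermi--Pasta--Ulam crystals up to dimension three, and collisional dynamics with soft walls of any stiffness.
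\end{abstract}

\maketitle

\section{Introduction.}

\subsection{Heat transport on a lattice}

\subsubsection{Hamiltonian dynamics}
Attach a displacement $q_x\in\R$ and a momentum $p_x\in\R$ to each site of a $d$-dimensional lattice $\Lambda$, with energy
\[
H=\sum_x\frac{p_x^2}2+\cV(q),\qquad \cV(q)=\sum_xV(q_x)+\sum_bU(r_b).
\]
Here $b=(x,y)$ runs over the bonds, oriented so that $y-x$ is one of the unit vectors $e_1,\dots,e_d$, and $r_b=q_y-q_x$. In anharmonic crystals, $U$ and $V$ are polynomials. In collisional models \cite{GL,LZ,PC} they vanish on an interval and form a wall outside it, so that the particles fly freely in their cells and exchange energy only on contact. In both cases the heat flux is expected to equal $-\kappa(T)\nabla T$ in a large system. For a purely Hamiltonian bulk this is a long-standing open problem \cite{BLR,GLM}.

\subsubsection{Self-consistent heat baths}
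Bolsterli, Rich and Visscher \cite{BRV} proposed to put a heat bath at every site, and to tune the interior baths so that they neither supply nor remove energy on average. Fourier's law is known for this model when the crystal is harmonic \cite{BLL}. Lefevere and Zambotti \cite{LZ} proved it for tracer particles moving between self-consistent hot scatterers. Both models can be solved because the carriers of energy, phonons or tracers, do not interact. Our subject is the interacting case.

Set $F_x=\partial_{q_x}\cV$. Given a coupling $\gamma>0$ and temperatures $T_x>0$, the dynamics has generator
\[
L=A+\gamma\sum_x\big(T_x\partial_{p_x}^2-p_x\partial_{p_x}\big),\qquad
A=\sum_x\big(p_x\partial_{q_x}-F_x\partial_{p_x}\big).
\]
It has a unique invariant measure $\mu$, and $\av\cdot$ denotes the average under $\mu$.

\subsubsection{Physical observables}
The local energy and the current across $b=(x,y)$ are
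\[
E_x=\frac{p_x^2}2+V(q_x)+\frac12\sum_{b\ni x}U(r_b),\qquad j_b=-\frac12(p_x+p_y)\,U'(r_b).
\]
For any numbers $t_x$ they satisfy
\begin{equation}\label{balance}
L\sum_xt_xE_x=\sum_{b=(x,y)}(t_y-t_x)\,j_b+\gamma\sum_xt_x(T_x-p_x^2).
\end{equation}
We work in the slab $\Lambda_N=\{0,\dots,N\}\times(\Z/N\Z)^{d-1}$. A \emph{profile} is a sequence $(T_n)_{0\le n\le N}$, and it defines $T_x=T_{x_1}$. The measure $\mu$ is then invariant under transverse translations. For $x$ in the layer $x_1=n$, put
\[
\cJ_n=\av{j_{(x,x+e_1)}},\qquad \cE_n=\gamma\big(T_n-\av{p_x^2}\big),
\]
with $\cJ_{-1}=\cJ_N=0$. Thus $\cE_n$ is the power delivered by a bath of layer $n$, and \eqref{balance} gives $\cE_n=\cJ_n-\cJ_{n-1}$. A profile is \emph{self-consistent} if
\[
T_0=T_L,\qquad T_N=T_R,\qquad \cE_n=0\quad\text{for }1\le n\le N-1 .
\]
The current $\cJ_n$ then has the same value $\cJ$ for all $0\le n<N$.

\subsection{Models and results.}
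Let $\cP$ be the class of smooth functions of finitely many variables which, with each of their derivatives, grow at most polynomially. Throughout the paper we assume the following.

\smallskip\noindent
{\bf (A)} \emph{The potentials $U,V$ are nonnegative and belong to $\cP$. The potential $U$ is convex and not constant. For some $c,C>0$ and $0\le\alpha<1/d$,}
\[
|U'|\le C(1+U)^{\frac12+\alpha},\qquad V''\ge-C,\qquad V(q)\ge cq^2-C,\qquad qV'(q)\ge cV(q)-C .
\]

We also need the equilibrium system to be free of phase transitions. For a cube $B\subset\Z^d$, let $\partial B$ be the set of sites outside $B$ with a neighbour in $B$. Let $\nu_\theta^\omega\propto e^{-H/\theta}\,dq_B\,dp_B$ be the Gibbs measure in $B$ with the displacements on $\partial B$ fixed at $\omega$. A Gibbs measure on $\Z^d$ is called \emph{tempered} if every moment of $q_x$ is bounded uniformly in $x$. Fix an interval $I=[T_-,T_+]\subset\,]0,\infty[$.

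\smallskip\noindent
{\bf (E)} \emph{For each $\theta\in I$ there is at most one tempered Gibbs measure. Moreover, uniformly in $B$, $\omega$ and $\theta\in I$, functions $\phi$ of $q_B$ satisfy}
\begin{equation}\label{poincare}
\Var_{\nu^\omega_\theta}(\phi)\le C\,\nu_\theta^\omega(|\nabla\phi|^2).
\end{equation}

The tempered Gibbs measure always exists, and we call it $\nu_\theta$. Proposition \ref{examples} shows that (E) holds \emph{on every interval $I$} in each of the following cases:
\begin{itemize}
\item[(a)] $\inf V''>0$;
\item[(b)] $U''$ is bounded, $V$ is convex, and $\liminf_{|q|\to\infty}V''(q)>0$.
\end{itemize}
Case (a) contains the $\varphi^4$ crystal $U=r^2/2$, $V=q^2/2+\lambda q^4$ for all $d$ and all $\lambda>0$. It also contains pinned Fermi--Pasta--Ulam crystals, with $U$ a convex quartic if $d\le3$ and any convex polynomial if $d\le2$. Case (b) contains collisional dynamics with soft walls, where $U$ and $V$ vanish on intervals and grow quadratically outside, as steeply as one wishes.

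To define the conductivity, take the torus $(\Z/M\Z)^d$ with all baths at temperature $\theta$. Its invariant measure is $\nu^M_\theta\propto e^{-H/\theta}$. With $J=\sum_xj_{(x,x+e_1)}$, set
\[
\kappa^{(M)}(\theta)=\frac1{\theta^2M^d}\int_0^\infty\nu^M_\theta\big(J\,e^{tL}J\big)\,dt .
\]

\begin{theorem}\label{main}
Assume {\rm(A)} and {\rm(E)}. Let $\gamma>0$, and let $T_L,T_R$ lie in the interior of $I$.
\begin{enumerate}
\item The Green--Kubo conductivity $\kappa(\theta)=\lim_{M\to\infty}\kappa^{(M)}(\theta)$ exists. It is finite, continuous and strictly positive on $I$.
\item For all large $N$ there is a self-consistent profile with values in $I$.
\item For every sequence of self-consistent profiles with values in $I$,
\[
\lim_{N\to\infty}N\cJ=\int_{T_R}^{T_L}\kappa(\theta)\,d\theta,\qquad
\lim_{N\to\infty}\ \max_{0\le n\le N}\big|T_n-h(n/N)\big|=0,
\]
where $h$ is the unique solution of
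\begin{equation}\label{heat}
\big(\kappa(h)\,h'\big)'=0,\qquad h(0)=T_L,\quad h(1)=T_R .
\end{equation}
Moreover, if $x_1/N\to s\in\,]0,1[$, then the measure $\mu$ seen from $x$ converges to $\nu_{h(s)}$ on every function of $\cP$.
\end{enumerate}
\end{theorem}

Equation \eqref{heat} says that $K(h)$ is affine, where $K$ is a primitive of $\kappa$. The linear profile of \cite{BLL} and the profile of the confined tracers of \cite{LZ} have this form, with $\kappa$ constant and $\kappa\propto\sqrt\theta$ respectively.

\subsubsection{Relation to earlier work}
The closest result is that of Bonetto, Lebowitz, Lukkarinen and Olla \cite{BLLO}, for a class of anharmonic crystals with the same baths. They proved that a self-consistent profile exists in each finite volume and that the Green--Kubo formula is finite. They obtained stronger estimates under the hypothesis that the profile stays bounded as $N$ grows. The existence of bounded profiles and Fourier's law were left open and, as far as we know, have remained so. Among related works, \cite{BO} treats the Green--Kubo formula for anharmonic chains with velocity flips, \cite{LO} the evolution of the stretch under a prescribed temperature profile, and \cite{Lu} functional inequalities for weakly anharmonic chains driven at the boundary.

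Several of our tools are borrowed. The use of the entropy production to bound the current comes from \cite{BLLO}, and the identification of local limits as Gibbs measures follows \cite{FFL}. Writing the current as a gradient, plus a term $Lu$, plus a small remainder is the principle of Varadhan's non-gradient method \cite{Va}. It was applied to stationary states in \cite{KLO}, and finite-volume correctors are used in \cite{FGW}. Our $L^2$ resolvent estimate is a form of the dimension-free hypocoercivity of \cite{DMS,BFLS,CLW}.

The entropy production controls only the momenta, so the remainder must vanish \emph{exactly} when the momenta are averaged. The main new point is that this is achieved by solving the Poisson equation in a block whose neighbours are frozen. The remainder is then a surface term, linear in the momenta of those neighbours, and hypocoercivity bounds its size. We also do without a maximum principle for the profile. We constrain the temperatures to lie in $I$, and show afterwards that the constraint is not active.

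\subsubsection{Organisation of the paper}
Section \ref{basic} treats the process with given temperatures and verifies (E) in the two main cases. Section \ref{block} studies a block with frozen surroundings and proves the Green--Kubo formula. Section \ref{noneq} derives local equilibrium and the law for the current, and then imposes self-consistency. Unless stated otherwise, constants $c,C$ depend only on $d,\gamma,U,V$ and $I$.

\section{The process with given temperatures.}\label{basic}

In this section $\Lambda$ is a slab or a torus and $T_x\in I$ for all $x$.

\subsection{The invariant measure}
We use the following standard facts about finite-dimensional Langevin diffusions \cite{Ho,MSH,HM}. The transition densities are positive, and jointly continuous in the endpoints and in the parameters. Suppose that $W\ge1$ has compact sublevel sets and that $LW^k\le-c_kW^k+C_k$. Harris' theorem then gives a unique invariant probability measure $\mu$. It has a smooth positive density, $\mu(W^k)<\infty$, and
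\begin{equation}\label{harris}
|e^{tL}\phi-\mu(\phi)|\le C'e^{-c't}\,\|\phi/W^k\|_\infty\,W^k .
\end{equation}
The constants $c',C'$ depend on $k$ and on the size of the system, and are locally uniform in the parameters.

\begin{prop}\label{moments}
There is a unique invariant measure $\mu$. Its moments are continuous functions of the temperatures, and $\av{L\phi}=0$ for $\phi\in\cP$. For every $k$,
\[
\av{|q_x|^k+|p_x|^k}\le C_k,
\]
with $C_k$ independent of $x$, of $\Lambda$ and of the temperatures.
\end{prop}

\begin{proof}
Put $m_x=1+p_x^2+V(q_x)+\sum_{b\ni x}U(r_b)$. Fix a site $x_0$ and an integer $R\ge1$, and define
\begin{equation}\label{weight}
w_x=\min\Big\{1,\Big(2-\frac{\dist(x,x_0)}R\Big)_+\Big\},\qquad Z_R=\sum_{\dist(x,x_0)\le R}m_x .
\end{equation}
Let $W=\sum_xw_x(E_x+\varepsilon p_xq_x+C_0)$. For $\varepsilon$ small and $C_0$ large, $W$ is comparable with $\sum_xw_xm_x$. We have $L(p_xq_x)=p_x^2-q_xF_x-\gamma p_xq_x$ and
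\[
\sum_xw_xq_xF_x=\sum_xw_xq_xV'(q_x)+\sum_b\Big(\frac{w_x+w_y}2\,r_b+(w_y-w_x)\frac{q_x+q_y}2\Big)U'(r_b).
\]
Convexity gives $rU'(r)\ge U(r)-U(0)$. By (A), both $|j_b|$ and $|(q_x+q_y)U'(r_b)|$ are at most $C(m_x+m_y)^{1+\alpha}$. Using \eqref{balance}, we obtain for small $\varepsilon$
\[
LW\le-cW+CR^d+CR^{-1}Z_{2R}^{1+\alpha},\qquad \sum_xT_x(\partial_{p_x}W)^2\le CW .
\]
Hence, for real $k\ge1$,
\begin{equation}\label{drift}
LW^k\le kW^{k-1}\Big(-cW+C\big(R^d+k+R^{-1}Z_{2R}^{1+\alpha}\big)\Big).
\end{equation}
When $R$ exceeds the diameter of $\Lambda$, we have $w\equiv1$ and the term with $Z_{2R}$ is absent. So \eqref{harris} applies for every $k$, which proves all the assertions except the uniform bound.

Average \eqref{drift} under $\mu$ and apply H\"older's inequality. In terms of the $L^k(\mu)$ norms,
\[
\|Z_R\|_k\le C_1\Big(R^d+k+R^{-1}\|Z_{2R}\|_{(1+\alpha)k}^{1+\alpha}\Big).
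\]
Since $d\alpha<1$, there is $R_0$ such that $R^{-1}(3C_12^dR^d)^{1+\alpha}\le R^d$ for $R\ge R_0$. We claim that $\|Z_R\|_k\le3C_1R^d$ whenever $R\ge R_0$ is a power of two and $1\le k\le R^d$. This is true when $R$ exceeds the diameter. It passes from $2R$ to $R$ because $(1+\alpha)k\le(2R)^d$. The claim follows by downward induction, and it bounds every moment of $m_{x_0}$.
\end{proof}

In particular, the limit points of $\nu_\theta^M$ as $M\to\infty$ are tempered Gibbs measures. Under (E), $\nu^M_\theta$ therefore converges to $\nu_\theta$ on $\cP$. The moments of $\nu_\theta$ are bounded uniformly for $\theta\in I$, and uniqueness shows that $\nu_\theta$ is continuous in $\theta$.

\subsection{Entropy production}
Define
\[
D_x\phi=p_x\phi-T_x\partial_{p_x}\phi .
\]
This function has zero mean if $p_x$ is Maxwellian at temperature $T_x$ given the other variables. The defect is measured by
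\[
\iota_x=\av{(p_x+T_x\partial_{p_x}\log f)^2}^{1/2},
\]
where $f$ is the density of $\mu$.

\begin{prop}\label{entropy}
For every $\phi\in\cP$,
\begin{equation}\label{score}
|\av{D_x\phi}|\le\iota_x\av{\phi^2}^{1/2},\qquad\text{and}\qquad
\sum_x\frac{\iota_x^2}{T_x}\le\sum_x\Big(\frac{\av{p_x^2}}{T_x}-1\Big).
\end{equation}
\end{prop}

\begin{proof}
Let $\eta$ be smooth, with $0\le\eta\le1$ and compact support in $]0,\infty[$. Define $\Psi$ by $\Psi''(s)=\eta(s)/s$ and $\Psi(0)=\Psi'(0)=0$. Then $0\le\Psi(s)\le C_\eta s$ and $0\le s\Psi'(s)-\Psi(s)\le s$. If $L^\dagger$ is the adjoint of $L$ for Lebesgue measure, the equation $L^\dagger f=0$ yields
\[
L^\dagger\Psi(f)=\gamma\,\frac{\eta(f)}f\sum_xT_x(\partial_{p_x}f)^2-\gamma|\Lambda|\big(f\Psi'(f)-\Psi(f)\big).
\]
Integrate against cut-off functions increasing to $1$. The left side disappears in the limit, since $f$ has all moments. Letting $\eta$ increase to $1$, we get
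\[
\sum_xT_x\av{(\partial_{p_x}\log f)^2}\le|\Lambda| .
\]
Integration by parts in $p_x$ is now justified, and it gives the first inequality. It also gives $\av{p_x\partial_{p_x}\log f}=-1$, and the second inequality follows by expanding $\iota_x^2$.
\end{proof}

In the slab, $\iota_x=\iota_n$ depends only on the layer $n$. Since $j_b=-\frac12(D_x+D_y)U'(r_b)$, Propositions \ref{moments} and \ref{entropy} give
\begin{equation}\label{slab}
|\cJ_n|\le C(\iota_n+\iota_{n+1}),\qquad
\gamma\sum_{n=0}^N\frac{\iota_n^2}{T_n}\le\cS:=-\sum_{n=0}^N\frac{\cE_n}{T_n}.
\end{equation}
The number $\cS$ is the entropy flow to the baths per unit time and unit cross-section.

We record two identities. If $\xi$ is a function of the displacements, then
\begin{equation}\label{virial}
L(p_x\xi)=T_x\partial_{q_x}\xi-F_x\xi+D_x(A\xi-\gamma\xi).
\end{equation}
For a bond $b=(x,y)$, use this with $\xi=F_y$, exchange $x$ and $y$, and subtract. With $G_x=AF_x-\gamma F_x$ we find
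\begin{equation}\label{rotation}
L(p_xF_y-p_yF_x)=(T_y-T_x)\,U''(r_b)+D_xG_y-D_yG_x .
\end{equation}

\subsection{The main examples}
For a cube $B$ and a boundary condition $\omega$, write
\[
\cG=\sum_{x\in B}\big(\theta\,\partial_{q_x}^2-F_x\partial_{q_x}\big).
\]
This operator is essentially self-adjoint on $C_c^\infty$, in the $L^2$ space of the displacements under $\nu^\omega_\theta$. Its kernel consists of the constants.

\begin{prop}\label{examples}
In cases {\rm(a)} and {\rm(b)}, condition {\rm(E)} holds on every interval $I$.
\end{prop}

\begin{proof}
\emph{The Poincar\'e inequality.} Let $\pi\propto e^{-Y(s)/\theta}ds$ be the conditional law of one displacement given all the others. We claim that, uniformly in the conditioning,
\begin{equation}\label{onesite}
\pi\big(\theta\,\psi'^2+V''\psi^2\big)\ge c\,\pi(\psi^2).
\end{equation}
This is clear in case (a). In case (b), choose $s_0>0$ such that $V''\ge c$ outside $[-s_0,s_0]$. The function $Y$ is a bounded perturbation of a uniformly convex function, so $\pi$ satisfies a uniform Poincar\'e inequality. Moreover $Y''\le C$ on $[-3s_0,3s_0]$, so
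\[
Y(s+2s_0)+Y(s-2s_0)\le2Y(s)+C\qquad\text{for }|s|\le s_0 .
\]
It follows that $\pi(|s|\le s_0)\le C\pi(|s|\ge s_0)$. Hence $\pi(\psi^2)\le C\Var_\pi(\psi)+C\pi(\psi^2;|s|\ge s_0)$, which proves \eqref{onesite}.

Let $\cW=-\cG+\nabla^2\cV$ act on vector fields indexed by $B$. Convexity of $U$ and \eqref{onesite} give $\cW\ge c$. The Helffer--Sj\"ostrand formula \cite{HS,He}
\[
\Cov(\phi,\psi)=\theta\,\nu^\omega_\theta\big(\nabla\psi\cdot\cW^{-1}\nabla\phi\big)
\]
then yields \eqref{poincare}.

\smallskip\noindent
\emph{Uniqueness in case {\rm(b)}.} The off-diagonal entries of $\cW$ are bounded and connect neighbours. Conjugation by $e^{\varepsilon|x|}$ thus changes $\cW$ by an operator of norm $O(\varepsilon)$, and $e^{\varepsilon|x|}\cW^{-1}e^{-\varepsilon|x|}$ is uniformly bounded for small $\varepsilon$. Let $\phi\in C_c^\infty$ be a local function of the displacements, and let $B$ be the centred cube of radius $R$. The derivative $\partial_{\omega_y}\nu_\theta^\omega(\phi)$ is $\pm\theta^{-1}$ times the covariance of $\phi$ with $U'(r_b)$, for a boundary bond $b$. It is therefore bounded by $C_\phi e^{-\varepsilon R}$. So the means of $\phi$ under two tempered Gibbs measures differ by $O(R^{d-1}e^{-\varepsilon R})$, for every large $R$.

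\smallskip\noindent
\emph{Uniqueness in case {\rm(a)}.} In a large centred cube, drive the diffusions generated by $\cG$ for two boundary conditions with the same Brownian motions. The pair is contracting, so it has a unique invariant law. Drawing the boundary conditions from two tempered Gibbs measures, we obtain a coupling $(q,q')$ of their restrictions to the cube. The difference $\delta=q-q'$ satisfies
\[
\dot\delta_x=-\big(V'(q_x)-V'(q'_x)\big)+\sum_{y\sim x}a_{xy}(\delta_y-\delta_x).
\]
The $a_{xy}\ge0$ are difference quotients of $U'$, and they have bounded moments of all orders. Take $w$ as in \eqref{weight} with $x_0=0$. Stationarity of $\sum w_x^2\delta_x^2$, together with
\[
(\delta_y-\delta_x)(w_y^2\delta_y-w_x^2\delta_x)\ge-(w_y-w_x)^2\delta_x\delta_y,
\]
gives $\sum_xw_x^2\,\E\delta_x^2\le C\sum_b(w_y-w_x)^2\,\E(a_{xy}|\delta_x\delta_y|)$. Put $S_R=\sum_{\dist(x,0)\le R}\E\delta_x^2$. Splitting according to whether $a_{xy}\le R$, we get $S_R\le CR^{-1}(S_{2R}+1)$. Iterate $d+1$ times and use $S_R\le CR^d$, to obtain $S_R\le C/R$. As $R$ is arbitrary, the two measures coincide.
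\end{proof}

\section{A block with frozen surroundings.}\label{block}

From now on we assume (E). Let $B=\{0,\dots,\ell-1\}^d$ with $\ell\ge2$, and freeze the displacements on $\partial B$ at $\omega$. The block evolves with generator
\[
L_B=A_B+\gamma\sum_{x\in B}\big(\theta\,\partial_{p_x}^2-p_x\partial_{p_x}\big),\qquad
A_B=\sum_{x\in B}\big(p_x\partial_{q_x}-F_x\partial_{p_x}\big).
\]
The measure $\nu^\omega_\theta$ is invariant. The adjoint $L_B^*$ with respect to it is obtained by changing the sign of $A_B$.

\subsection{The Poisson equation}
Call a function of $(q_B,p_B,\omega,\theta)$ \emph{tame} if it is smooth and each of its derivatives is bounded by a polynomial in $(q_B,p_B)$, locally uniformly in $(\omega,\theta)$.

\begin{prop}\label{poisson}
Let $G$ be tame, with $\nu_\theta^\omega(G)=0$. The equations $-L_Bu=G$ and $\nu^\omega_\theta(u)=0$ have a unique tame solution. In the norms of $L^k(\nu^\omega_\theta)$,
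\begin{equation}\label{resolvent}
\|u\|_k\le C\|G\|_k,\qquad k=2,4,
\end{equation}
with $C$ independent of $\ell$, $\omega$ and $\theta\in I$.
\end{prop}

\begin{proof}
\emph{Regularity.} Statements of this kind are proved in \cite{Ta,Ko}. We give the argument in order to include the parameters, and in this step constants may depend on $\ell$.

The Lyapunov function of Proposition \ref{moments}, with $w\equiv1$, works in the block. Indeed, for a boundary bond, convexity gives $q\,\partial_qU(\pm(q-\omega_y))\ge U(\pm(q-\omega_y))-U(\mp\omega_y)$. By \eqref{harris}, $u=\int_0^\infty e^{tL_B}G\,dt$ is the only centred solution of polynomial growth, and its growth is locally uniform in $(\omega,\theta)$.

To bound its derivatives at $z_0=(q_0,p_0)$, put $\rho=(2+|z_0|)^{-m}$ and
\[
\tilde u(t,q,p)=u\big(q_0+\rho^2tp_0+\rho^3q,\ p_0+\rho p\big).
\]
On the unit ball, $\tilde u$ solves
\[
\big(\partial_t+p\cdot\nabla_q+\gamma\theta\Delta_p+\tilde b\cdot\nabla_p\big)\tilde u=-\rho^2\tilde G .
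\]
Any given number of derivatives of $\tilde b$ are bounded independently of $z_0$ if $m$ is large. The interior estimates for this hypoelliptic operator \cite{Ho} thus give polynomial bounds on all derivatives of $u$ in $(q_B,p_B)$.

Finally, the difference of the solutions for two values of the parameters satisfies
\[
-L_B(u'-u)=G'-G+(L_B'-L_B)u',\qquad \nu(u'-u)=(\nu-\nu')(u'),
\]
where primes refer to the second value. By the bounds just obtained, $u$ is locally Lipschitz in the parameters, and its difference quotients converge to the solution of the differentiated equations. Iterating this proves that $u$ is tame.

\smallskip\noindent
\emph{The case $k=2$.} Write $\nu=\nu_\theta^\omega$, and let $\Pi$ be the average over the momenta. By the Gaussian Poincar\'e inequality,
\begin{equation}\label{micro}
\|u-\Pi u\|_2^2\le\theta\|\nabla_pu\|_2^2=\gamma^{-1}\nu(uG).
\end{equation}
For $\phi\in C_c^\infty$ depending on $q_B$, set $\zeta=p\cdot\nabla\phi$. Then $-L_B^*\zeta=\cG\phi+\zeta_1$, where
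\[
\zeta_1=\sum_{x,y}(p_xp_y-\theta\delta_{xy})\,\partial_{q_x}\partial_{q_y}\phi+\gamma\zeta,\qquad \Pi\zeta_1=0 .
\]
Inequality \eqref{poincare} gives $\|\nabla\phi\|_2\le C\|\cG\phi\|_2$. Since $\nabla^2\cV\ge-C$, Bochner's identity
\[
\|\cG\phi\|_2^2=\theta^2\sum_{x,y}\|\partial_{q_x}\partial_{q_y}\phi\|_2^2+\theta\,\nu\big(\nabla\phi\cdot\nabla^2\cV\,\nabla\phi\big)
\]
bounds the second derivatives in the same way. Hence $\|\zeta\|_2+\|\zeta_1\|_2\le C\|\cG\phi\|_2$, and
\[
|\nu(\Pi u\,\cG\phi)|=\big|\nu(G\zeta)-\nu\big((u-\Pi u)\zeta_1\big)\big|\le C\big(\|G\|_2+\|u-\Pi u\|_2\big)\|\cG\phi\|_2 .
\]
The functions $\cG\phi$ are dense among the centred functions of $q_B$. So $\|\Pi u\|_2\le C(\|G\|_2+\|u-\Pi u\|_2)$. With \eqref{micro}, this proves the case $k=2$.

\smallskip\noindent
\emph{The case $k=4$.} Let $\bar P_t=t^{-1}\int_0^t(e^{sL_B}-\nu)\,ds$. Since $\bar P_tG=(u-e^{tL_B}u)/t$, this operator has norm at most $C/t$ on $L^2$. Its norm on $L^\infty$ is at most $2$. By interpolation, its norm on $L^4$ is at most $1/2$ for some $t$ independent of $\ell,\omega,\theta$. Now
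\[
u=\bar P_tu+\frac1t\int_0^t(u-e^{sL_B}u)\,ds,\qquad \|u-e^{sL_B}u\|_4\le s\|G\|_4,
\]
and therefore $\|u\|_4\le t\|G\|_4$.
\end{proof}

The regularity step also applies on a fixed torus, to $L$ and to its adjoint. In particular, the integral defining $\kappa^{(M)}$ converges.

\subsection{Decomposition of the current}
Let $J_B$ be the sum of $j_b$ over the $\ell^{d-1}(\ell-1)$ bonds in direction $e_1$ with both ends in $B$. We write $J_B=\sum_{x\in B}p_xc_x(q_B)$. In the rest of this section, $\|\cdot\|_k$ is the norm of $L^k(\nu_\theta)$.

\begin{prop}\label{corrector}
For each $\ell$ there are a function $\chi(\omega)\in C_c^\infty$ and a tame function $u_\theta(q_B,p_B,\omega)$, vanishing for $\omega$ outside the support of $\chi$, such that $-L_Bu_\theta=\chi J_B$. Uniformly in $\theta\in I$ and $x\in B$, they satisfy $\|(1-\chi)c_x\|_2\le\ell^{-d}$ and
\begin{equation}\label{sizes}
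\sum_{x\in B}\|\partial_{p_x}u_\theta\|_2^2\le C\ell^d,\qquad
\sum_{y\in\partial B}\|\partial_{q_y}u_\theta\|_2^2\le C\ell^{d+\frac12}.
\end{equation}
\end{prop}

\begin{proof}
Let $u$ be the solution given by Proposition \ref{poisson} for $G=J_B$. Given the displacements, $J_B$ is Gaussian with variance $\theta\sum_xc_x^2$. Hence $\|J_B\|_4\le C\ell^{d/2}$. Integrating \eqref{resolvent} and \eqref{micro} over $\omega$, we get
\[
\|u\|_4\le C\ell^{d/2},\qquad \|\nabla_pu\|_2^2\le C\ell^d .
\]

Each $y\in\partial B$ has exactly one neighbour $x(y)$ in $B$. Let $r_y$ be the stretch of the bond joining them. Each site of $B$ equals $x(y)$ for at most $d$ sites $y$. Put
\[
\Gamma=\Big(1+\sum_{y\in\partial B}U''(r_y)^{4d}\Big)^{\frac1{2d}},
\]
so that $U''(r_y)^2\le\Gamma$ for all $y$. By H\"older's inequality,
\[
|A_B\Gamma|\le\Gamma+\Big(\sum_{y\in\partial B}|U'''(r_y)\,p_{x(y)}|^{4d}\Big)^{\frac1{2d}} .
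\]
Estimating both terms in $L^{2d}$ gives $\|\Gamma\|_2+\|A_B\Gamma\|_2\le C\ell^{1/2}$. Now integrate the identity $L_B(u^2)=-2uJ_B+2\gamma\theta|\nabla_pu|^2$ against $\Gamma$, first at fixed $\omega$. This yields
\begin{equation}\label{weighted}
\gamma\theta\,\nu_\theta\big(\Gamma|\nabla_pu|^2\big)=\nu_\theta(\Gamma uJ_B)-\tfrac12\nu_\theta(u^2A_B\Gamma)\le C\ell^{d+\frac12}.
\end{equation}

The function $J_B$ does not depend on $\omega$. Differentiating the Poisson equation therefore gives
\[
-L_B\,\partial_{q_y}u=U''(r_y)\,\partial_{p_{x(y)}}u .
\]
By \eqref{resolvent},
\[
\sum_y\Var_{\nu_\theta^\omega}(\partial_{q_y}u)\le C\,\nu^\omega_\theta\big(\Gamma|\nabla_pu|^2\big).
\]
For the means, differentiate $\nu^\omega_\theta(u)=0$, which gives $\nu_\theta^\omega(\partial_{q_y}u)=\pm\theta^{-1}\Cov(u,U'(r_y))$. If $\sum_ya_y^2=1$, then \eqref{poincare} bounds the variance of $\sum_y\pm a_yU'(r_y)$ by $C\nu_\theta^\omega(\Gamma)$. By duality,
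\[
\sum_y\nu_\theta^\omega(\partial_{q_y}u)^2\le C\,\nu^\omega_\theta(u^2)\,\nu^\omega_\theta(\Gamma).
\]
Integrating the last two displays over $\omega$ and using \eqref{weighted}, we see that $u$ satisfies \eqref{sizes}.

Finally set $u_\theta=\chi u$, where $\chi(\omega)=\chi_0(\omega/\rho)$, the function $\chi_0\in C_c^\infty$ takes values in $[0,1]$, and $\chi_0=1$ near the origin. At fixed $\ell$, both $\|\nabla\chi\|_\infty$ and $\|(1-\chi)c_x\|_2$ tend to $0$ as $\rho\to\infty$, uniformly in $\theta\in I$. It suffices to take $\rho$ large.
\end{proof}

Place the block and its boundary inside a slab or a torus with temperatures $T_x$. The function $u_\theta$ belongs to $\cP$ and depends on no momentum outside $B$. Comparing $L$ with $L_B$, we obtain the exact identity
\begin{equation}\label{key}
\begin{split}
J_B={}&-Lu_\theta+\gamma\sum_{x\in B}(T_x-\theta)\,\partial_{p_x}^2u_\theta\\
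&+\sum_{x\in B}D_x\big((1-\chi)c_x\big)+\sum_{y\in\partial B}D_y\big(\partial_{q_y}u_\theta\big).
\end{split}
\end{equation}
The second line is controlled by the entropy production, through \eqref{score}. The sum in the first line becomes a temperature gradient once it is averaged in equilibrium.

\begin{prop}\label{gradient}
For all real numbers $(t_x)_{x\in B}$,
\[
\gamma\sum_{x\in B}t_x\,\nu_\theta(\partial_{p_x}^2u_\theta)=-\theta^{-2}\sum_{b=(x,y)\subset B}(t_y-t_x)\,\nu_\theta(j_bu_\theta).
\]
\end{prop}

\begin{proof}
Let $\tilde E_x$ be defined like $E_x$, but with weight $1$ instead of $\frac12$ for the bonds leaving $B$. Put $X=\sum_{x\in B}t_x\tilde E_x$. As in \eqref{balance},
\[
L_B^*X=-\sum_{b\subset B}(t_y-t_x)\,j_b-\gamma\sum_{x\in B}t_x(p_x^2-\theta).
\]
Since $X$ is even and $J_B$ is odd in the momenta, $\nu_\theta(u_\theta L_B^*X)=-\nu_\theta(\chi J_BX)=0$. We conclude with $\nu_\theta((p_x^2-\theta)u_\theta)=\theta^2\nu_\theta(\partial_{p_x}^2u_\theta)$.
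\end{proof}

\subsection{The Green--Kubo formula}
The conductivity of the block is the continuous function
\[
\kappa_\ell(\theta)=\frac{\nu_\theta(J_Bu_\theta)}{\theta^2\,\ell^{d-1}(\ell-1)} .
\]

\begin{prop}\label{GK}
Part {\rm(1)} of Theorem \ref{main} holds, and $\sup_I|\kappa-\kappa_\ell|\le C\ell^{-1/4}$.
\end{prop}

\begin{proof}
Work on the torus of side $M$ at temperature $\theta$, and write $\nu=\nu^M_\theta$. Let $v\in\cP$ be the centred solution of $-L^*v=J$, where $L^*$ is the adjoint in $L^2(\nu)$. It is translation invariant, so for every site $x$ and every bond $b$ in direction $e_1$,
\[
\gamma\theta\,\nu\big((\partial_{p_x}v)^2\big)=\nu(vj_b)=\theta^2\kappa^{(M)} .
\]
Since $\nu(vD_x\phi)=\theta\nu(\phi\,\partial_{p_x}v)$, it follows that
\begin{equation}\label{linear}
|\nu(vD_x\phi)|\le C\sqrt{\kappa^{(M)}}\;\nu(\phi^2)^{1/2}.
\end{equation}
Applied to $j_b=-\frac12(D_x+D_y)U'(r_b)$, this gives $\kappa^{(M)}\le C$.

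For a lower bound, integration by parts in the momenta and then in the displacements gives
\[
\nu\big(v\,L(p_xF_y-p_yF_x)\big)=-\nu\big(J\,(p_xF_y-p_yF_x)\big)=\theta^2\nu\big(U''(r_b)\big).
\]
By \eqref{rotation} and \eqref{linear}, $\kappa^{(M)}\ge c\,\nu(U''(r_b))^2$. The right side has a positive limit as $M\to\infty$, because $U''\ge0$ is not identically zero and $r_b$ has a positive density under $\nu_\theta$.

Now multiply \eqref{key} by $v$ and average, with $T_x\equiv\theta$. The left side gives $\ell^{d-1}(\ell-1)\theta^2\kappa^{(M)}$, and the term $-Lu_\theta$ gives $\nu(Ju_\theta)$. Let $M\to\infty$ at fixed $\ell$, so that all local norms converge to those of $\nu_\theta$. By \eqref{linear} and Proposition \ref{corrector}, the second line of \eqref{key} contributes at most
\[
C+C|\partial B|^{1/2}\ell^{\frac d2+\frac14}\le C\ell^{d-\frac14}.
\]
The function $J-J_B$ is linear in the momenta. The terms with a momentum outside $B$ are orthogonal to $u_\theta$. The others involve only the two faces of $B$ orthogonal to $e_1$. By Gaussian integration by parts and \eqref{sizes}, they contribute at most $C\ell^{(d-1)/2}\ell^{d/2}$ to $\nu(Ju_\theta)$. Altogether,
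\[
\limsup_{M\to\infty}|\kappa^{(M)}(\theta)-\kappa_\ell(\theta)|\le C\ell^{-1/4}.
\]
As $\ell$ is arbitrary, $\kappa^{(M)}(\theta)$ converges. Its limit is the uniform limit of the continuous functions $\kappa_\ell$.
\end{proof}

\section{The slab out of equilibrium.}\label{noneq}

Call a sequence of profiles, indexed by $N$, \emph{regular} if it takes values in $I$ and
\begin{equation}\label{regular}
\sum_{n=0}^N\iota_n^2\le\frac CN .
\end{equation}
We first study regular sequences. We then show that self-consistency produces them.

\subsection{Local equilibrium}
Let $\tau_x$ denote translation by $x$.

\begin{prop}\label{LTE}
A regular sequence satisfies
\begin{equation}\label{H1}
\sum_{n=0}^{N-1}\Big((T_{n+1}-T_n)^2+\cJ_n^2\Big)\le\frac CN .
\end{equation}
Let $(\phi_\theta)_{\theta\in I}$ be functions in $\cP$ of a fixed set of variables, jointly continuous and polynomially bounded uniformly in $\theta$. Then, for every $\delta>0$,
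\[
\lim_{N\to\infty}\ \max_{\delta N\le x_1\le(1-\delta)N}\big|\av{\tau_x\phi_{T_x}}-\nu_{T_x}(\phi_{T_x})\big|=0 .
\]
\end{prop}

\begin{proof}
The bound on the currents follows from \eqref{slab}. By \eqref{regular}, $\max_x\iota_x\to0$. Consider any limit point of $\mu$ seen from sites depending on $N$, along which the nearby temperatures converge to numbers $\theta_x$. Such limit points exist, and moments converge, by Proposition \ref{moments}. By \eqref{score} and \eqref{virial}, the functions
\begin{equation}\label{ibp}
p_x\phi-\theta_x\partial_{p_x}\phi\qquad\text{and}\qquad\theta_x\partial_{q_x}\xi-F_x\xi
\end{equation}
have zero mean in the limit, for all $\phi\in\cP$ and all $\xi\in\cP$ depending on the displacements. This also holds at sites on the faces of the slab, where $F_x$ contains one bond fewer.

In particular, in the limit, $q_x$ has a positive conditional density proportional to $e^{-\cV/\theta_x}$ given its neighbours. So $U''(r_b)$ has a positive mean under every limit point. By compactness, $\av{U''(r_b)}\ge c$ for all bonds and all large $N$. Averaging \eqref{rotation} now gives
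\[
|T_{n+1}-T_n|\le C(\iota_n+\iota_{n+1}),
\]
which proves \eqref{H1}.

It follows that all the $\theta_x$ have the same value $\theta$. If the sites move away from the faces, \eqref{ibp} says that the momenta are independent Maxwellians, independent of the displacements, and that the displacements have the Gibbs conditional laws in every cube. The limit point is tempered, so it equals $\nu_\theta$ by (E). The last assertion follows by considering subsequences.
\end{proof}

\subsection{The law for the current}
Let $h_N$ be the piecewise linear function on $[0,1]$ with $h_N(n/N)=T_n$, and let $g_N(s)=N\cJ_{\lfloor Ns\rfloor}$. For a regular sequence, \eqref{H1} says that $h_N'$ and $g_N$ are bounded in $L^2(0,1)$. So every subsequence has a further subsequence along which
\begin{equation}\label{conv}
h_N\to h\ \text{ uniformly},\qquad h_N'\to h',\quad g_N\to g\ \text{ weakly in }L^2 .
\end{equation}

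\begin{prop}\label{fourier}
Every such limit satisfies $g=-\kappa(h)\,h'$ almost everywhere.
\end{prop}

\begin{proof}
Fix $\varphi\in C_c^\infty(]0,1[)$ and $\ell$. For $n/N$ in the support of $\varphi$, apply \eqref{key} to the block $B+ne_1$ with $\theta=T_n$, and average under $\mu$. The term $Lu_\theta$ has zero mean.

Each difference $T_x-T_n$ is a sum of at most $\ell$ increments of the profile. By Proposition \ref{LTE}, its coefficient $\av{\partial_{p_x}^2u_{T_n}}$ differs from its equilibrium value by $o(1)$, uniformly in $n$. Proposition \ref{gradient} thus gives
\begin{equation}\label{local}
\ell^{d-1}\sum_{i=0}^{\ell-2}\cJ_{n+i}=-\sum_{i=0}^{\ell-2}\big(a_i(T_n)+o(1)\big)(T_{n+i+1}-T_{n+i})+R_n .
\end{equation}
Here $a_i(\theta)$ is the sum of $\theta^{-2}\nu_\theta(j_bu_\theta)$ over the bonds of $B$ joining the layers $i$ and $i+1$. These functions are continuous, and $\sum_ia_i=\ell^{d-1}(\ell-1)\kappa_\ell$. The remainder $R_n$ is the mean of the second line of \eqref{key}.

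We bound $R_n$ by \eqref{score}. By Proposition \ref{LTE}, the norms under $\mu$ that appear differ from the equilibrium norms by $o(1)$. Hence, for $N$ large, Proposition \ref{corrector} gives
\[
|R_n|\le2\ell^{-d}\sum_{x\in B}\iota_{n+x_1}+C\ell^{\frac d2+\frac14}\Big(\sum_{y\in\partial B}\iota_{n+y_1}^2\Big)^{1/2}.
\]
Summing over $n$, with the Cauchy--Schwarz inequality and \eqref{regular},
\[
\sum_n|R_n|\le C+C\ell^{\frac d2+\frac14}|\partial B|^{1/2}\le C\ell^{d-\frac14}.
\]

Multiply \eqref{local} by $\varphi(n/N)$, sum over $n$, and divide by $\ell^{d-1}(\ell-1)$. The terms $o(1)$ disappear as $N\to\infty$, since $\sum_n|T_{n+1}-T_n|\le C$. By \eqref{conv} we obtain
\[
\Big|\int_0^1\varphi\,\big(g+\kappa_\ell(h)\,h'\big)\,ds\Big|\le C\|\varphi\|_\infty\,\ell^{-1/4}.
\]
Let $\ell\to\infty$ and use Proposition \ref{GK}.
\end{proof}

\subsection{Self-consistency and the temperature profile}
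Let $[t]_I$ be the point of $I$ closest to $t$. Call a profile \emph{constrained} if $T_0=T_L$, $T_N=T_R$ and
\[
T_n=\big[\av{p_x^2}\big]_I\qquad\text{for }x_1=n,\quad1\le n\le N-1 .
\]
By Proposition \ref{moments}, the right side defines a continuous map of $I^{N-1}$ into itself. Constrained profiles therefore exist for every $N$, by Brouwer's theorem. Every self-consistent profile with values in $I$ is constrained. In the interior layers, a constrained profile satisfies
\begin{equation}\label{signs}
\cE_n\le0\ \text{ if }T_n>T_-,\qquad \cE_n\ge0\ \text{ if }T_n<T_+ .
\end{equation}

\begin{prop}\label{final}
Every sequence of constrained profiles is regular, and $h_N$ converges uniformly to the solution of \eqref{heat}. For large $N$, every constrained profile is self-consistent.
\end{prop}

\begin{proof}
Let $\beta_n$ be the affine function of $n$ with $\beta_0=1/T_L$ and $\beta_N=1/T_R$. It lies between $1/T_+$ and $1/T_-$. By \eqref{signs}, $(1/T_n-\beta_n)\,\cE_n\ge0$ for all $n$. Using $\cE_n=\cJ_n-\cJ_{n-1}$ and \eqref{slab},
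\[
\frac\gamma{T_+}\sum_n\iota_n^2\le\cS\le-\sum_n\beta_n\cE_n=\sum_{n=0}^{N-1}(\beta_{n+1}-\beta_n)\,\cJ_n\le\frac C{\sqrt N}\Big(\sum_n\iota_n^2\Big)^{1/2}.
\]
This is \eqref{regular}.

Take a subsequence satisfying \eqref{conv}. By Proposition \ref{fourier}, $K(h)'=-g$, and $K$ is strictly increasing by Proposition \ref{GK}. Consider a compact subinterval of $]0,1[$ on which $h>T_-$. By uniform convergence and \eqref{signs}, $g_N$ is nonincreasing there for large $N$. So $K(h)$ is convex on every interval where $h>T_-$. In the same way, it is concave on every interval where $h<T_+$.

Suppose that the open set $\{h>\max(T_L,T_R)\}$ is not empty. On one of its components, $K(h)$ would be convex and larger inside than at both ends, which is impossible. So $h\le\max(T_L,T_R)$, and likewise $h\ge\min(T_L,T_R)$. Thus $h$ stays in the interior of $I$, and $K(h)$ is both convex and concave. It is affine, which means that $h$ solves \eqref{heat}.

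The limit does not depend on the subsequence, so the whole sequence converges uniformly. For large $N$ we therefore have $T_-<T_n<T_+$ for all $n$, and \eqref{signs} gives $\cE_n=0$ in the interior layers. Since the sequence was arbitrary, this holds for all constrained profiles once $N$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is Proposition \ref{GK}. Part (2) and the convergence of the profile follow from Proposition \ref{final}. For a self-consistent profile, $g_N$ is the constant $N\cJ$. By Proposition \ref{fourier} it converges to $-K(h)'=K(T_L)-K(T_R)$. Local equilibrium follows from Proposition \ref{LTE} and the continuity of $\nu_\theta$ in $\theta$.
\end{proof}

\begin{rem}\label{branch}
The proof is unchanged if $T_L,T_R$ depend on $N$ and converge to interior points of $I$. So, for boundary temperatures in a compact subset of the interior of $I$ and for $N$ large, no self-consistent profile with values in $I$ touches $T_-$ or $T_+$. A continuous family of self-consistent profiles which starts from a constant profile therefore cannot leave $I$. Theorem \ref{main} thus covers every state that can be reached continuously from equilibrium by varying the boundary temperatures in that compact set.
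\end{rem}

\begin{rem}
The law for the current does not require self-consistency. If $T_n=h(n/N)$ for a Lipschitz function $h:[0,1]\to I$, then $\cS=\sum_n(T_{n+1}^{-1}-T_n^{-1})\cJ_n$, and \eqref{slab} shows that the sequence is regular. Hence $g_N$ converges weakly to $-\kappa(h)h'$.
\end{rem}

\section{Conclusions and prospects.}

With self-consistent baths, Fourier's law holds for interacting lattice dynamics at fixed values of all microscopic parameters. The conductivity that determines the nonlinear profile is the equilibrium Green--Kubo coefficient. Besides moment bounds, the proof uses two inputs: the entropy production is of order $1/N$, and the resolvent of a finite block in equilibrium is bounded independently of its size.

Several questions are not settled here. We do not prove that the self-consistent profile is unique at finite $N$. Nor do we exclude other solutions, disconnected from equilibrium, whose temperatures tend to $0$ or to infinity as $N$ grows. The walls in our collisional models are soft. For hard walls, or for baths acting only at the scatterers as in \cite{LZ}, the estimate \eqref{sizes} would need a new proof. Finally, our constants degenerate as $\gamma\to0$, so the result says nothing about the purely Hamiltonian lattice.

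\end{document}
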